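\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem*{Thm-A}{Theorem A}
\newtheorem*{Thm-B}{Theorem B}
\newtheorem*{Thm-C}{Theorem C}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\XX}{\mathbb{X}}\newcommand{\LL}{\mathbb{L}}
\newcommand{\ZZ}{\mathbb{Z}}\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}\newcommand{\CC}{\mathbb{C}}
\newcommand{\Se}{\mathbb{S}}
\newcommand{\Pp}{\mathcal{P}}\newcommand{\Qq}{\mathcal{Q}}
\newcommand{\Dd}{\mathcal{D}}\newcommand{\Ee}{\mathcal{E}}
\newcommand{\vx}{\vec{x}}\newcommand{\vc}{\vec{c}}\newcommand{\vv}{\vec{v}}
\newcommand{\vu}{\vec{u}}\newcommand{\vs}{\vec{s}}\newcommand{\vom}{\vec{\omega}}
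\newcommand{\ii}{\mathrm{i}}\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\svect}{\underline{\mathrm{vect}}\textrm{-}\XX}
\newcommand{\coh}{\mathrm{coh}\textrm{-}\XX}
\newcommand{\Db}{\mathrm{D}^b}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}

\title[Triangle singularities and Gepner stability]{Triangle singularities, Gepner stability, and automorphisms of stable categories of vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kussin, Lenzing and Meltzer proved that the stable category $\svect$ of vector bundles on a weighted projective line with three weights is fractional Calabi-Yau of dimension $1-2\chi$. We refine this to an essentially unique stability condition in which all line bundle twists act by rotations, the Serre functor adds $1-2\chi$ to each phase, and all indecomposable bundles of rank two are stable. Existence and uniqueness hold, more generally, for the graded matrix factorizations of any weighted homogeneous polynomial, in any characteristic. This proves Toda's Gepner conjecture in full, together with the uniqueness he expected.

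For $\chi<0$ we then decide for which weights all automorphisms of $\svect$ are generated by the suspension and the automorphisms of $\coh$. We also show that exceptional objects of $\svect$ are in general not determined, up to suspension, by their classes.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\XX$ be a weighted projective line \cite{GL} with weights $p_1,p_2,p_3\geq2$, over an algebraically closed field $k$ of arbitrary characteristic. Its Euler characteristic is $\chi=1/p_1+1/p_2+1/p_3-1$. Its Picard group $\LL$ has generators $\vx_1,\vx_2,\vx_3$ and relations $p_i\vx_i=\vc$. We write $q:\LL\to\QQ$ for the homomorphism with $q(\vc)=1$. By Theorems A and B of Kussin, Lenzing and Meltzer \cite{KLM}, the category $\svect$ of vector bundles modulo line bundles is triangulated, has a tilting object, and is fractional Calabi-Yau of dimension $1-2\chi$; its indecomposable bundles of rank two are exceptional.

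The Calabi-Yau property concerns a power of the Serre functor. We show that it comes from a property of the Serre functor itself. Let $\sigma=(Z,\Pp)$ be a stability condition in Bridgeland's sense \cite{Br}. We say that an automorphism $\Phi$ \emph{rotates $\sigma$ by $s$} if $\Phi\Pp(\phi)=\Pp(\phi+s)$ for all $\phi$ and $Z\circ\Phi=e^{\ii\pi s}Z$. Two stability conditions are \emph{proportional} if they lie in one orbit of the usual action of $\CC$. By $\phi^+$ and $\phi^-$ we denote the largest and the smallest Harder-Narasimhan phase of an object.

\begin{Thm-A}
For each weight triple the following holds.
\begin{enumerate}
\item[(1)] Up to proportionality, $\svect$ has exactly one stability condition $\sigma=(Z,\Pp)$ that is rotated by $2q(\vv)$ under each line bundle twist $(\vv)$.
\item[(2)] The Serre functor rotates $\sigma$ by $1-2\chi$. If $\phi^-(F)-\phi^+(E)>1-2\chi$, then each morphism $E\to F$ of vector bundles factors through a direct sum of line bundles. This bound is optimal.
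\item[(3)] Each indecomposable bundle of rank two is $\sigma$-stable. The semistable objects with minimal $|Z|$ are exactly the shifts of the Auslander bundles.
\end{enumerate}
\end{Thm-A}

The category $\svect$ consists of the $\LL$-graded matrix factorizations of $x_1^{p_1}+x_2^{p_2}+x_3^{p_3}$. Assertion (1) does not depend on the shape of this polynomial.

\begin{Thm-B}
Let $\LL$ be a finitely generated abelian group of rank one, $\vc\in\LL$, and $q:\LL\to\QQ$ a homomorphism with $q(\vc)=1$. Let $k[x_1,\ldots,x_n]$ be $\LL$-graded with all $q(\deg x_i)>0$, and let $W$ be a polynomial of degree $\vc$ without linear terms.

Then the category $\MF^\LL(W)$ of graded matrix factorizations has a stability condition $(Z,\Pp)$ that is rotated by $2q(\vv)$ under each twist $(\vv)$. It is unique up to proportionality, and $Z$ is a multiple of the supertrace \eqref{eq:ZW}. The size of a minimal semistable factorization $X$ is at most a constant multiple of $|Z(X)|$.
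\end{Thm-B}

For $k=\CC$, $\LL=\ZZ$ and an isolated singularity, the existence statement is Toda's conjecture \cite[Conjecture~1.2]{To}. Uniqueness is suggested in the introduction of the same paper. Theorem B also covers the maximal gradings of invertible polynomials, for which existence is conjectured in \cite{OT}.

Uniqueness gives control over automorphisms, that is, over $k$-linear exact self-equivalences up to isomorphism. In \cite[Section~9.3]{KLM} it is asked whether (i) below holds for $\chi<0$, and (ii) is expected to hold for all such weights.

\begin{Thm-C}
For $\chi<0$ the following assertions are equivalent.
\begin{enumerate}
\item[(i)] The automorphism group of $\svect$ is generated by the suspension and the automorphisms of $\coh$.
\item[(ii)] Each automorphism of $\svect$ sends indecomposable bundles of rank two to bundles of rank two.
\item[(iii)] The weights are pairwise coprime, or they are $(2,a,b)$ with $a,b$ coprime, or they are $(3,3,c)$ with $c$ prime to $3$.
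\end{enumerate}
\end{Thm-C}

Two further problems from \cite[Section~9.5]{KLM} are affected. Theorem A(2) gives a factorization property for $\chi<0$, with phases in the role of slopes. Theorem~\ref{thm:classes} shows that, for all triples with $\chi<0$ except possibly twelve, there are exceptional objects which have the same class in the Grothendieck group and are not shifts of each other.

We next describe earlier work. Toda's conjecture was known for simple singularities \cite{Ta,KST}, where uniqueness is due to Qiu \cite{Qiu}, and in the cases treated in \cite{To}. Recently, smooth quintic threefolds were treated in \cite{OAI}, and Fano hypersurfaces of degrees $3$, $4$ and $6$ by Wu \cite{Wu}. The strongest result known to us is due to Aravena, Liu and Tevelev \cite{ALT}, who prove existence for all smooth complex hypersurfaces in ordinary projective space. They form tensor products with quiver categories of type $\mathbb{A}$ and then pass to hyperplane sections. Their tensor construction also yields the existence part of Theorem A(1) over $\CC$, and both \cite{ALT} and \cite{Wu} contain a weighted restriction theorem, of which Proposition~\ref{prop:moves}(a) is a version.

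Our existence proof has the same outline as that of \cite{ALT}. We carry out the tensor step by a deformation argument, which works in each characteristic and gives the sharp estimate behind Theorem A(3). What is new in Theorem B is uniqueness, and existence for arbitrary weights, gradings, characteristics and singular loci. Our transfer lemma is modeled on a theorem of Polishchuk \cite[Theorem~2.1.2]{Po}, and the treatment of finite covers follows an idea of Li \cite{Li}.

The paper is organized as follows. Section~\ref{sect:basics} fixes notation. In Section~\ref{sect:unique} we transfer stability conditions along functors and prove uniqueness. Section~\ref{sect:powers} constructs the stability condition for sums of powers, and Section~\ref{sect:proofs} deduces Theorems B and A. Section~\ref{sect:aut} deals with automorphisms and exceptional objects, and Section~\ref{sect:comments} lists what remains open. Results of \cite{KLM} are numbered as in the arXiv version of March 2012.

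\section{Definitions and basic properties}\label{sect:basics}

\subsection{Matrix factorizations}
Let $\LL$, $\vc$, $q$, $P=k[x_1,\ldots,x_n]$ and $W$ be as in Theorem B. Thus $\LL/\ZZ\vc$ is finite and $W\in\mm^2$, where $\mm=(x_1,\ldots,x_n)$. We allow $W=0$. A \emph{variable} is a member $x$ of some system of $n$ homogeneous generators of $P$. We write $\vx$ for its degree and call $q(\vx)$ its \emph{relative degree}.

A matrix factorization is a sequence $(X^j)_{j\in\ZZ}$ of finitely generated graded free $P$-modules with $X^{j+2}=X^j(\vc)$, together with a periodic differential of square $W$. The homotopy category $\MF^\LL(W)$ is triangulated, with $[2]=(\vc)$. Since $P$ has finite global dimension, it is equivalent to the absolute derived category of factorizations by arbitrary finitely generated graded modules; see \cite{Pos,BFK}. Hence each finitely generated graded $P/(W)$-module, for instance $k=P/\mm$, defines an object, and short exact sequences yield triangles. Morphisms starting in a free factorization are computed up to homotopy.

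Each object $X$ has a minimal representative, with all matrix entries in $\mm$. A summand $P(\vv)$ of $X^{-j}$ in this representative is called a \emph{generator} of $X$, of \emph{phase} $j+2q(\vv)$ and of \emph{class} $\vv+\ZZ\vc$. Generators related by periodicity are identified. Let $N(X)$ be the number of generators and $g(X)\subset\RR$ the set of their phases. The \emph{supertrace} is the additive function
\begin{equation}\label{eq:ZW}
Z_W(X)=\sum e^{\ii\pi\gamma},
\end{equation}
where $\gamma$ runs through the phases of all generators.

Let $x$ be a variable of relative degree $r$, and write $W=W_0+xW_1$ with $W_0$ free of $x$. We have the restriction $h^*:\MF^\LL(W)\to\MF^\LL(W_0)$, $X\mapsto X/xX$, and the direct image $h_*$. The object $h_*F$ is represented by the tensor product of $F$ with the rank one factorization $(x,W_1)$. So its generators are those of $F$ together with those of $F(-\vx)[1]$. There are the standard adjunctions and triangles
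\begin{gather}
h_*(\vx)[-1]\dashv h^*\dashv h_*\dashv h^*(\vx)[-1],\label{eq:adj}\\
X(-\vx)\xrightarrow{x}X\to h_*h^*X\to,\qquad F(-\vx)[1]\to h^*h_*F\to F\to.\label{eq:tri}
\end{gather}
Put $\vs=\vx_1+\cdots+\vx_n$. We will use the following facts.
\begin{enumerate}
\item[(F1)] The multiplicity of $P(\vv)$ in $X^{-j}$ is the dimension of $\Hom(X,k(\vv)[j])$, and also that of $\Hom(k(\vv+\vs)[j-n],X)$.
\item[(F2)] If $\min g(X)>\max g(Y)$, then $\Hom(X,Y)=0$.
\item[(F3)] In a triangle, the generators of the middle term occur, with multiplicities, among those of the outer terms.
\item[(F4)] If $g(X)$ does not meet $(\gamma,\gamma+1]$, there is a triangle $X''\to X\to X'\to$ such that $X''$ has the generators of $X$ of phase $>\gamma$, and $X'$ has the others.
\end{enumerate}
Here (F1) follows by applying \eqref{eq:adj} to all variables, and (F3) from the form of a mapping cone. For (F2) and (F4) note that a morphism does not lower the phase of a generator, and that the differential lowers it by less than one.

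\subsection{Stability conditions}
A stability condition $\sigma=(Z,\Pp)$ is understood as in \cite[Definition~1.1]{Br}, with no finiteness assumption. We abbreviate Harder-Narasimhan by HN. The \emph{mass} $m(X)$ is the sum of the $|Z(A)|$ over the HN-factors $A$ of $X$.

\begin{definition}
A stability condition on $\MF^\LL(W)$ is \emph{Gepner} if each twist $(\vv)$ rotates it by $2q(\vv)$. It is \emph{supported} if there is a constant $C$ with $N(X)\leq C|Z(X)|$ for all semistable $X$.
\end{definition}

We need two results of Bridgeland \cite[Lemmas~6.1 and~6.4, Theorem~7.1]{Br}.
\begin{enumerate}
\item[(B1)] Two stability conditions with the same central charge agree if, for some $\eps<1$, we have $\Pp(\phi)\subset\Pp'[\phi-\eps,\phi+\eps]$ for all $\phi$.
\item[(B2)] Let $\sigma$ be supported and $0<\eps<1/10$. Let $Z'$ be additive with $|Z'(X)-Z(X)|<\sin(\pi\eps)|Z(X)|$ for all semistable $X$. Then there is a stability condition $(Z',\Pp')$ whose functions $\phi^\pm$ differ from those of $\sigma$ by less than $\eps$.
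\end{enumerate}
The bound $1/10$ is admissible in (B2) because each category $\Pp(\phi-\frac25,\phi+\frac25)$ has finite length. Indeed, on its non-zero objects the additive function $\mathrm{Re}(e^{-\ii\pi\phi}Z)$ has a positive lower bound.

\section{Transfer and uniqueness}\label{sect:unique}

\subsection{The transfer lemma}

\begin{lemma}\label{lem:tame}
For each stability condition on $\MF^\LL(W)$ there is a constant $B$ such that, for each $X\neq0$, every member of $g(X)$ lies within $B$ of an HN-phase of $X$, and all HN-phases of $X$ lie in $[\min g(X)-B,\max g(X)+B]$.
\end{lemma}
\begin{proof}
Up to shift there are only finitely many objects $k(\vv)$. So the HN-phases of $k(\vv)[j]$ stay at bounded distance from $j+2q(\vv)$. For semistable $X$ the first claim now follows from (F1), and for general $X$ from (F3). The first HN-factor has a non-zero map to $X$, and $X$ has a non-zero map to its last HN-factor. Hence (F2) gives the second claim.
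\end{proof}

\begin{lemma}[Transfer]\label{lem:transfer}
Let $\Phi$ be an exact functor between two categories of matrix factorizations, with a left adjoint $\Psi$. Assume that the sets $g(X)$ and $g(\Phi X)$ have uniformly bounded Hausdorff distance. Let $(Z,\Pp)$ be a stability condition on the target with $\Phi\Psi\Pp(\phi)\subset\Pp(\geq\phi)$ for all $\phi$. Then $(Z\circ\Phi,\Phi^{-1}\Pp)$ is a stability condition on the source.
\end{lemma}
\begin{proof}
By assumption $\Phi$ kills no non-zero object. After enlarging $B$, Lemma~\ref{lem:tame} holds with the HN-phases of $\Phi X$ in place of those of $X$.

Fix $\phi$ and $X=X_0$, and let $G_0\to\Phi X\to H\to$ be the triangle with $G_0\in\Pp(>\phi)$ and $H\in\Pp(\leq\phi)$. We construct triangles
\[
\Psi G_l\to X_l\to X_{l+1}\to,\qquad G_l\to\Phi X_l\to H\to,\qquad G_l\in\Pp(>\phi+l).
\]
Given the second triangle, define the first one by adjunction. Since $\Phi\Psi G_l\in\Pp(>\phi+l)$, the map $\Phi\Psi G_l\to\Phi X_l$ factors uniquely through $G_l$. The resulting map $\Phi\Psi G_l\to G_l$ is split by the unit. Its kernel $K$ thus lies in $\Pp(>\phi+l)$, and the octahedral axiom yields the next triangle with $G_{l+1}=K[1]$.

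\underline{Step 1: Vanishing.} Let $\Phi X\in\Pp(>\phi)$ and $\Phi Y\in\Pp(\leq\phi)$. Then $\Hom(\Psi G_l,Y)=0$ for all $l$, so $\Hom(X_l,Y)\to\Hom(X,Y)$ is onto. Since $H=0$, all generators of $X_l$ have phase $>\phi+l-B$. By (F2) we get $\Hom(X,Y)=0$.

\underline{Step 2: Truncation.} For arbitrary $X$ we have $g(X_l)\subset(-\infty,\phi+B]\cup(\phi+l-B,\infty)$. For $l>4B+1$, (F4) gives a triangle $X''\to X_l\to X'\to$ with $\Phi X''\in\Pp(>\phi+2B)$ and $\Phi X'\in\Pp(\leq\phi+2B)$. Uniqueness of truncations implies $\Phi X''\cong G_l$ and $\Phi X'\cong H$. The fibre of $X\to X'$ is an iterated extension of $X''$ and $\Psi G_0,\ldots,\Psi G_{l-1}$, so $\Phi$ sends it to $\Pp(>\phi)$.

We have lifted the truncation of $\Phi X$ at $\phi$ to the source. HN-filtrations now exist by induction on the number of HN-factors of $\Phi X$.
\end{proof}

Let $x$ be a variable of relative degree $r\leq1/2$, and let $\sigma=(Z,\Pp)$ be rotated by $2r$ under $(\vx)$. By \eqref{eq:tri} we have $h_*h^*\Pp(\phi)\subset\Pp[\phi,\phi+1-2r]$. Hence $\sigma_0=(Zh_*,h_*^{-1}\Pp)$ is a stability condition on $\MF^\LL(W_0)$, the \emph{restriction} of $\sigma$ to $x=0$. Each twist that rotates $\sigma$ rotates $\sigma_0$ by the same amount. Writing $\sigma_0=(Z_0,\Pp_0)$, we have
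\begin{equation}\label{eq:ext}
Z=\frac{Z_0\circ h^*}{1-e^{-2\pi\ii r}},\qquad h_*\Pp_0(\phi)\subset\Pp(\phi)\quad\text{for all }\phi.
\end{equation}

\subsection{Uniqueness}

\begin{proposition}[Rigidity]\label{prop:rigid}
Let $r\leq1/2$, and let $\sigma_0$ be a stability condition on $\MF^\LL(W_0)$ that is rotated by $2r$ under $(\vx)$. Then at most one stability condition $\sigma$ on $\MF^\LL(W)$ satisfies \eqref{eq:ext}. If $\sigma_0$ is Gepner, so is $\sigma$.
\end{proposition}
\begin{proof}
Let $(Z,\Pp)$ and $(Z,\Pp')$ satisfy \eqref{eq:ext}, let $X\in\Pp(\phi)$, and put $\eps=1-2r<1$. By \eqref{eq:adj} we have $h^*X\in\Pp_0[\phi,\phi+\eps]$. So in the triangles
\[
X((j-1)\vx)\to X(j\vx)\to C_j\to,\qquad C_j=h_*h^*X(j\vx),
\]
the object $C_j$ lies in $\Pp'[\phi+2jr,\phi+2jr+\eps]$. Let $G\in\Pp'(\psi)$.

If $\psi>\phi+\eps$, then $\Hom(G,C_j)=0$ for $j\leq0$. Hence $\Hom(G,X(j\vx))\to\Hom(G,X)$ is onto for all $j\leq0$. Its source vanishes for $j\ll0$ by (F2), so $\Hom(G,X)=0$.

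If $\psi<\phi-\eps$, then $\Hom(C_j[-1],G)=0$ for $j\geq1$. Hence $\Hom(X(j\vx),G)\to\Hom(X,G)$ is onto for all $j\geq0$, and we get $\Hom(X,G)=0$ in the same way.

Thus $X\in\Pp'[\phi-\eps,\phi+\eps]$, and (B1) gives $\Pp=\Pp'$. For the last claim apply this to $\Pp'(\phi)=\Pp(\phi+2q(\vv))(-\vv)$.
\end{proof}

\begin{theorem}[Uniqueness]\label{thm:unique}
Any two Gepner stability conditions on $\MF^\LL(W)$ are proportional, and their central charges are multiples of $Z_W$.
\end{theorem}
\begin{proof}
We use induction on $n$. If some variable has relative degree $\leq1/2$, then the two restrictions are proportional by induction. The claims follow from Proposition~\ref{prop:rigid} and $Z_{W_0}\circ h^*=Z_W$.

It remains to treat the case where all $r_i=q(\vx_i)$ exceed $1/2$, which includes $n=0$. Then $W=0$, so $P$ is an object of our category. Let $\sigma$ be Gepner and $X\neq0$, and consider the triangle $X\to C\to X(-\vx_i)[1]\to$ of the cone of $x_i$. The HN-phases of the third term are those of $X$, lowered by $2r_i-1>0$. Therefore the first HN-factor of $X$ maps non-trivially to $C$, and $C$ maps non-trivially to the last HN-factor of the third term. This shows
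\[
\phi^+(C)=\phi^+(X),\qquad\phi^-(C)=\phi^-(X)+1-2r_i.
\]
Taking these cones successively for all $i$ turns a minimal $X$ into $X/\mm X$. This is a direct sum of objects $k(\vv)[j]$, one for each generator. Comparing with the case $X=P$ we find
\[
\phi^+(X)=\max g(X)+\phi^+(P),\qquad\phi^-(X)=\min g(X)+\phi^-(P).
\]
For semistable $X$ this gives $\phi^+(P)-\phi^-(P)=\min g(X)-\max g(X)\leq0$. So $P$ is semistable, and its phase determines the slicing. Finally, the differential of a minimal $X$ strictly raises the phases of generators. Hence $X$ is an iterated extension of its generators $P(\vv)[j]$, and $Z=Z(P)Z_W$.
\end{proof}

\section{Sums of powers}\label{sect:powers}

For integers $p_1,\ldots,p_n\geq2$ let $\LL$ be generated by $\vc,\vx_1,\ldots,\vx_n$ with relations $p_i\vx_i=\vc$. We put $\Dd(p_1,\ldots,p_n)=\MF^\LL(x_1^{p_1}+\cdots+x_n^{p_n})$.

\begin{theorem}\label{thm:powers}
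The category $\Dd(p_1,\ldots,p_n)$ has a Gepner stability condition with $Z(k)=1$ and the following properties.
\begin{enumerate}
\item[(i)] Each semistable $X$ satisfies $N(X)\leq2^n|Z(X)|$.
\item[(ii)] Each semistable $X$ satisfies $|Z(X)|\geq1$, with equality exactly for the objects $k(\vv)[j]$.
\item[(iii)] The modules $P/(x_1^{r_1},\ldots,x_n^{r_n})$ with $0<r_i<p_i$ are stable.
\end{enumerate}
\end{theorem}

The proof is by induction on $n$ and occupies this section. For $n=0$ the category is $\Db(k)$. Now put $x=x_n$, $p=p_n$, $\Ee=\Dd(p_1,\ldots,p_n)$ and $\Dd=\Dd(p_1,\ldots,p_{n-1})$, and let $\sigma=(Z,\Pp)$ be the stability condition already constructed on $\Dd$.

\subsection{Adding one variable}
The grading group $\LL'$ of $\Dd$ is a subgroup of $\LL$, and $\LL/\LL'$ is cyclic of order $p$, generated by $\vx$. Hence $\MF^\LL(W_0)$ is the direct sum of the categories $\Dd(j\vx)$, $0\leq j<p$. For $j\in\ZZ$ we define $I_j:\Dd\to\Ee$ by $I_jE=h_*E(j\vx)$, and we let $R_jX$ be the component of $h^*X(-j\vx)$ in $\Dd$. Then $I_{j+p}=I_j[2]$, and \eqref{eq:adj} gives
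\begin{equation}\label{eq:IR}
R_j\dashv I_j\dashv R_{j-1}[-1],\qquad N(X)=\sum_{j=0}^{p-1}N(R_jX).
\end{equation}
From the factorization $(x,x^{p-1})$ we read off that $R_jI_jE=E$, $R_{j-1}I_jE=E[1]$, and $R_mI_j=0$ for $m\not\equiv j-1,j$ modulo $p$.

\begin{lemma}\label{lem:sod}
\begin{enumerate}
\item[(a)] If $X\neq0$, then $R_mX\neq0$ for at least two residues $m$ modulo $p$.
\item[(b)] For $0<r<p$ the functor $J_rE=E\otimes k[x]/(x^r)$ is an equivalence from $\Dd$ to $\Ee_r=\{X\mid R_mX=0\text{ for }m\not\equiv-r,0\}$. In particular, $I_j$ identifies $\Dd$ with $\{X\mid R_mX=0\text{ for }m\not\equiv j-1,j\}$.
\item[(c)] The subcategories $I_1\Dd,\ldots,I_{p-1}\Dd$ form a semiorthogonal decomposition: each $X$ has a filtration with successive factors $I_1E_1(X),\ldots,I_{p-1}E_{p-1}(X)$, for exact functors $E_j:\Ee\to\Dd$.
\item[(d)] The object $I_0E[1]$ is an iterated extension of $I_1E,\ldots,I_{p-1}E$.
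\end{enumerate}
\end{lemma}
\begin{proof}
(a) Otherwise the degrees of all generators of $X$ lie in one coset of $\LL'$. Then the differential $\partial$ involves $x$ only through $u=x^p$. Differentiating $\partial^2=W_0+u$ with respect to $u$ gives a contracting homotopy.

(b) The factorization $(x^r,x^{p-r})$ shows that $J_rE\in\Ee_r$ and $R_0J_rE=E$. Further, $J_rE$ is filtered with factors $I_{1-r}E,\ldots,I_0E$. For $Y\in\Ee_r$ it follows that $\Hom(Y,J_rE)=\Hom(Y,I_0E)=\Hom(R_0Y,E)$. So $J_r$ is a fully faithful right adjoint of $R_0|_{\Ee_r}$. The cone of the unit $Y\to J_rR_0Y$ lies in $\Ee_r$ and is killed by $R_0$. It vanishes by (a).

(c) For $1\leq j<m\leq p-1$ we have $R_mI_j=0$, which is semiorthogonality. Put $X_0=X$, and let $X_j$ be the cone of the counit $I_jR_{j-1}X_{j-1}[-1]\to X_{j-1}$. Inductively, $R_0,\ldots,R_{j-1}$ kill $X_j$ for $j\leq p-1$. So $X_{p-1}=0$ by (a).

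(d) The object $E\otimes k[x]/(x^p)$ is zero in $\Ee$. Its twist by $(p-1)\vx$ is filtered with successive factors $I_0E,\ldots,I_{p-1}E$.
\end{proof}

\subsection{A path of stability conditions}
For $0\leq t\leq2/p$ we define real numbers $\theta_j=\theta_j(t)$ by
\[
\theta_0=tp/2-1,\qquad\theta_j=tj\quad(1\leq j\leq p-1),\qquad\theta_{j+p}=\theta_j+2.
\]
Then $\theta_0\leq0$, $\theta_p\geq tp$, and $\theta_{j+1}-\theta_j\geq t$ for all $j$. By Lemma~\ref{lem:sod}(c) there is a unique additive function $Z_t$ on $\Ee$ with $Z_t(I_jE)=e^{\ii\pi tj}Z(E)$ for $1\leq j\leq p-1$. By Lemma~\ref{lem:sod}(d), $Z_tI_j$ is a positive multiple of $e^{\ii\pi\theta_j}Z$ for every $j\in\ZZ$. We call a stability condition $(Z_t,\Qq)$ on $\Ee$ \emph{adapted} if
\begin{equation}\label{eq:adapted}
I_j\Pp(\phi)\subset\Qq(\phi+\theta_j)\quad\text{for all }\phi
\end{equation}
holds for every $j$.

\begin{lemma}\label{lem:window}
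Assume \eqref{eq:adapted} for $j=m$ and $j=m+1$.
\begin{enumerate}
\item[(a)] If $X\in\Qq(\phi)$, then $R_mX\in\Pp[\phi-\theta_m,\phi+1-\theta_{m+1}]$.
\item[(b)] Let $t>0$, and let $G\to X\to H\to$ be a triangle with $G\in\Qq(\geq\psi)$, $H\in\Qq(\leq\psi)$ and $R_mX=0$. Then $R_mG=R_mH=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assertion (a) follows from $\Hom(R_mX,E)=\Hom(X,I_mE)$ and $\Hom(E,R_mX)=\Hom(I_{m+1}E,X[1])$. In (b), the object $R_mH\cong R_mG[1]$ has all phases $\leq\psi+1-\theta_{m+1}$ and also all phases $\geq\psi+1-\theta_m$. So it is zero.
\end{proof}

The next estimate is the key point, since its constant does not depend on $t$.

\begin{lemma}[Mass estimate]\label{lem:mass}
Let $t>0$ and let $(Z_t,\Qq)$ be adapted. Then each $X\in\Qq(\phi)$ satisfies
\[
\sum_{j=0}^{p-1}m(R_jX)\leq2|Z_t(X)|,\qquad N(X)\leq2^n|Z_t(X)|.
\]
If equality holds in the first estimate, then each HN-factor of $R_jX$ has phase $\phi-tj$ or $\phi+1-t(j+1)$.
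\end{lemma}
\begin{proof}
Put $c_j=e^{\ii\pi(tj+(t-1)/2)}/(2\sin(\pi t/2))$. Then $c_j-c_{j-1}=e^{\ii\pi tj}$. Evaluation on $I_1\Dd,\ldots,I_{p-1}\Dd$ therefore shows
\begin{equation}\label{eq:Zt}
Z_t(X)=\sum_{j=0}^{p-1}c_jZ(R_jX).
\end{equation}
By Lemma~\ref{lem:window}(a), each HN-factor $A$ of $R_jX$, $0\leq j<p$, has its phase in $[\phi-tj,\phi+1-t(j+1)]$. So the phase of $c_jZ(A)$ differs from $\phi$ by at most $(1-t)/2$, and
\[
\mathrm{Re}\bigl(e^{-\ii\pi\phi}c_jZ(A)\bigr)\geq|c_j|\sin(\pi t/2)\,|Z(A)|=\tfrac12|Z(A)|.
\]
Equality holds only at the ends of the interval. Summation gives the first estimate. The second one follows from \eqref{eq:IR}, since $N\leq2^{n-1}m$ on $\Dd$ by induction and (F3).
\end{proof}

\begin{proposition}\label{prop:path}
For $t=2/p$ there exists an adapted stability condition.
\end{proposition}
\begin{proof}
\underline{Step 1: The case $t=0$.} This is a gluing construction in the sense of \cite{CP}. Let $\Qq_0(\phi)$ be the extension closure of $I_1\Pp(\phi),\ldots,I_{p-1}\Pp(\phi)$. For $1\leq j,m\leq p-1$ the space $\Hom(I_jE,I_mF)$ equals $\Hom(E,F)$ if $m=j$, equals $\Hom(E[1],F)$ if $m=j-1$, and is zero otherwise. Let $E,F$ be semistable, with $E$ of larger phase than $F$. Then $\Hom(I_jE,I_mF)=0$, and for $j\neq m$ also $\Hom(I_jE,I_mF[1])=0$.

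We refine the filtration of Lemma~\ref{lem:sod}(c) by HN-filtrations in $\Dd$. The last vanishing allows us to interchange neighboring factors until the phases decrease. So $(Z_0,\Qq_0)$ is a stability condition. It is adapted by Lemma~\ref{lem:sod}(d). Since $N(I_jE)=2N(E)$, its semistable objects satisfy $N\leq2^n|Z_0|$. Note also that each $E_m$ sends $\Qq_0(\phi)$ to $\Pp(\phi)$.

\underline{Step 2: Deformation.} Let $(Z_s,\Qq_s)$ be adapted, where for $s=0$ we take the one from Step 1. Fix $0<\eps<1/20$, with $4\eps<s$ if $s>0$. We have
\[
Z_t=\sum_{j=1}^{p-1}\Bigl(\sum_{l=1}^je^{\ii\pi tl}\Bigr)Z\circ R_j,
\]
and $Z$ is a multiple of the supertrace. So $|Z_t-Z_s|\leq C|t-s|N$ for a constant $C$ independent of $s$ and $t$. Moreover $N\leq2^n|Z_s|$ on semistable objects. By (B2) there is $\eta>0$, depending on $\eps$ but not on $s$, with the following property. For $s<t\leq\min(s+\eta,2/p)$ there is a stability condition $(Z_t,\Qq_t)$ at distance $<\eps$ from $\Qq_s$, and $|\theta_j(t)-\theta_j(s)|<\eps$ for all $j$. We claim that it is adapted.

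Let $0\neq E\in\Pp(\phi)$, $X=I_jE$ with $0\leq j<p$, and $\alpha=\phi+\theta_j(s)$. It suffices to show that $X$ is $\Qq_t$-semistable, since its phase is then within $\eps$ of $\alpha$ and is determined by $Z_t(X)$. Assume not, and let $G\to X\to H\to$ be the triangle given by the first HN-factor $G$. Both $G$ and $H$ lie in $\Qq_s(\alpha-2\eps,\alpha+2\eps)$. We show that they belong to $I_j\Dd$, distinguishing three cases.

(1) Let $s>0$. For $m\not\equiv j-1,j$ we have $R_mH\cong R_mG[1]$. By Lemma~\ref{lem:window}(a), the phases of $R_mG$ and $R_mH$ lie in one interval of length at most $1-s+4\eps<1$. So both vanish, and Lemma~\ref{lem:sod}(b) applies.

(2) Let $s=0$ and $j\neq0$. For $m\neq j$ we have $E_m(H)\cong E_m(G)[1]$, while $E_m(G)$ and $E_m(H)$ lie in $\Pp(\phi-2\eps,\phi+2\eps)$. So both vanish.

(3) Let $s=0$ and $j=0$. We treat this case last, so that \eqref{eq:adapted} is already known for $\Qq_t$ and the indices $1,\ldots,p-1$. Then Lemma~\ref{lem:window}(b) gives $R_mG=R_mH=0$ for $1\leq m\leq p-2$, and Lemma~\ref{lem:sod}(b) applies.

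Thus our triangle is the image of a triangle $E'\to E\to E''\to$ in $\Dd$. Since $I_j$ sends HN-filtrations to HN-filtrations for $\Qq_s$, the objects $E'$ and $E''$ lie in $\Pp(\phi-2\eps,\phi+2\eps)$. Hence $E'$ is a subobject of $E$ in the heart $\Pp(\phi-\frac12,\phi+\frac12]$, and the phase of $Z(E')$ is at most $\phi$. As $Z_tI_j$ is a multiple of $Z$, the phase of $Z_t(G)$ is at most that of $Z_t(X)$. This contradicts the choice of $G$.

\underline{Step 3: Conclusion.} One application of Step 2 leads from $0$ to some $t_1>0$. We then fix $\eps$ with $4\eps<t_1$ and reach $2/p$ in finitely many steps of length at most $\eta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:powers}}
Let $t=2/p$, so that $\theta_j=2j/p$ for all $j$, and let $(Z_t,\Qq)$ be adapted. We extend $\sigma$ to a Gepner stability condition $\sigma_0$ on $\bigoplus_j\Dd(j\vx)$ by letting $(\vx)$ rotate by $2/p$. Since $c_j=e^{2\pi\ii j/p}/(1-e^{-2\pi\ii/p})$, formulas \eqref{eq:Zt} and \eqref{eq:adapted} say that \eqref{eq:ext} holds. By Proposition~\ref{prop:rigid}, $(Z_t,\Qq)$ is Gepner. The object $k=I_0k$ is semistable with $Z_t(k)=1$, and (i) is Lemma~\ref{lem:mass}.

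Concerning (ii), let $0\neq X\in\Qq(\phi)$. At least two of the $R_jX$, $0\leq j<p$, are non-zero, and each of these has mass $\geq1$. So $|Z_t(X)|\geq1$ by Lemma~\ref{lem:mass}. In particular, semistable objects with $|Z_t|=1$ are stable. Assume $|Z_t(X)|=1$. Then some $A=R_jX$ has mass $1$, so it is of the form $k(\vv)[l]$, and its phase is $\phi-\theta_j$ or $\phi+1-\theta_{j+1}$. Accordingly, \eqref{eq:IR} gives a non-zero map $X\to I_jA$ or $I_{j+1}A[-1]\to X$ between stable objects of phase $\phi$. This map is an isomorphism.

Concerning (iii), Lemma~\ref{lem:window}(b) shows that $\Ee_r$ is closed under HN-factors, and under subobjects in each $\Qq(\phi)$. So we obtain a stability condition on $\Ee_r\cong\Dd$. It is Gepner, hence proportional to $\sigma$ by Theorem~\ref{thm:unique}. Therefore $J_r$ preserves stability, and (iii) follows by induction.\qed

\section{Proofs of Theorems B and A}\label{sect:proofs}

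\subsection{Arbitrary polynomials}
We call $W$, with its grading, \emph{good} if $\MF^\LL(W)$ has a supported Gepner stability condition. Let $\gamma$ be an automorphism of finite order that rescales the variables and fixes $W$. Then $\gamma^*$ preserves each Gepner stability condition. Indeed, it fixes $Z_W$, so by Theorem~\ref{thm:unique} it acts on the slicing as a shift, and this shift has finite order.

\begin{proposition}\label{prop:moves}
Let $x$ be a variable of relative degree $r$, and $W_0=W|_{x=0}$.
\begin{enumerate}
\item[(a)] If $r\leq1/2$ and $W$ is good, then $W_0$ is good.
\item[(b)] If $r\geq1/2$ and $W_0$ is good, then $W$ is good.
\item[(c)] Let $\delta:\LL\to\ZZ$ be the surjection that is a positive multiple of $q$. Then $W$ is good for $\LL$ if and only if it is good for the $\ZZ$-grading given by $\delta$.
\item[(d)] Let $\LL=\ZZ$ and $\deg x=w$. Let $W'$ arise from $W$ by substituting $x=y^w$ with $\deg y=1$. If $W'$ is good, then $W$ is good.
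\end{enumerate}
\end{proposition}
\begin{proof}
In each case we apply Lemma~\ref{lem:transfer} to a functor $\Phi$ that commutes with twists and satisfies $N(\Phi X)\geq N(X)$. The transferred stability condition is then Gepner and supported. Case (a) is restriction. In the other cases $g(\Phi X)=g(X)$, and it remains to check the condition on $\Phi\Psi$.

(b) Take $\Phi=h^*$ and $\Psi=h_*(\vx)[-1]$. By \eqref{eq:tri}, $\Phi\Psi F$ is an extension of $F$ and $F(\vx)[-1]$. If $F$ has phase $\phi$, the latter object has phase $\phi+2r-1\geq\phi$.

(c) The kernel $H$ of $\delta$ is finite. The functor $\delta_*$ that coarsens the grading has the two-sided adjoint $\delta^*$ given by $(\delta^*X)_{\vv}=X_{\delta(\vv)}$. We have $\delta^*\delta_*E=\bigoplus_{\vv\in H}E(\vv)$ and $q(H)=0$. So $\Phi=\delta^*$ gives one implication.

For the other one take $\Phi=\delta_*$. The group $H$ acts on $\delta_*\delta^*X=\bigoplus_{\vv}X_{\delta(\vv)}$ by translating the index, making it free over $k[H]$. A composition series of $k[H]$ yields a filtration with factors $\delta_*\delta^*X\otimes_{k[H]}k_\lambda$, for characters $\lambda$ of $H$. Since $H\cap\ZZ\vc=0$, each $\lambda$ extends to a character of $\LL/\ZZ\vc$. Multiplying the summand of index $\vv$ by $\lambda(\vv)$ identifies the corresponding factor with $\gamma^*X$, where $\gamma(x_i)=\lambda(\vx_i)x_i$. As $\gamma$ fixes $W$, all factors are semistable of phase $\phi$ if $X$ is.

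(d) Let $\pi:P\to P'$ be the substitution and $\Phi=\pi^*$. Since $\Hom_P(P',P)\cong P'(w-1)$, its left adjoint is $\Psi=\pi_*(w-1)$. We have $P'\otimes_PP'=P'[y']/\prod_\zeta(y'-\zeta y)$, where $\zeta$ runs through the $w$-th roots of unity with multiplicities. The ideals generated by the partial products form a filtration with factors $\bigl(P'[y']/(y'-\zeta y)\bigr)(-j)$, $0\leq j<w$. So $\Phi\Psi F$ is filtered by objects $\gamma^*F(w-1-j)$ with $\gamma(y)=\zeta y$. None of them has smaller phase than a semistable $F$.
\end{proof}

\begin{proof}[Proof of Theorem B]
By Theorem~\ref{thm:unique} it suffices to show that each $W$ is good. Replacing $\LL$ by a group containing it with finite index replaces $\MF^\LL(W)$ by a finite direct sum of copies. So we may assume $q(\LL)=\frac1d\ZZ$ with $d$ even. By (c) and (d) we may further assume that $\LL=\ZZ$, that all variables have degree one, and that $W$ has degree $d$.

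The polynomial $\sum_{i=1}^n(x_i^d+y_i^d)$ is good by Theorem~\ref{thm:powers} and (c). Choose $\zeta$ with $\zeta^d=-1$, and restrict successively to $y_i-\zeta x_i=0$. By (a), the zero polynomial in $P$, taken in degree $d$, is good.

Now write $W=\sum_lf_lg_l$ with forms $f_l,g_l$ of degree $d/2$, and adjoin variables $u_l$ of degree $d/2$. The polynomial $U=\sum_lu_lg_l$ vanishes when all $u_l$ are set to zero, so it is good by (b). The elements $u_l-f_l$ are again variables of relative degree $1/2$, and restriction to their zero set turns $U$ into $W$. So $W$ is good by (a).
\end{proof}

\begin{remark}
Let $k=\CC$ and $\LL=\ZZ$, and let $W$ have an isolated singularity. After rescaling, our central charge is $Z_W$, which is the one prescribed by Toda. By (F1) it is a linear combination of Euler forms, hence numerical. The objects $k(j)$ generate the category up to direct summands \cite[Appendix~A]{KMV}. So (F1) also bounds the total dimension of $\Hom^\bullet(F,X)$ by $C_FN(X)$ for each fixed $F$. The last assertion of Theorem B thus gives the support property on the full numerical Grothendieck group.
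\end{remark}

\subsection{Weight triples}\label{ssect:triples}
By \cite{Or} and \cite[Proposition~C.1]{KLM} we may identify $\svect$ with $\Dd(p_1,p_2,p_3)$, compatibly with twists, such that the Auslander bundles become the objects $k(\vv)$. We recall three facts from \cite[Theorems~3.7, 4.2 and~6.1, Corollary~6.2]{KLM}.
\begin{itemize}
\item The Serre functor is $\Se=(\vom)[1]$, where $\vom=\vc-\vx_1-\vx_2-\vx_3$.
\item We have $\svect\cong\Db(\Sigma)$, where $\Sigma=k\vec{\mathbb{A}}_{p_1-1}\otimes k\vec{\mathbb{A}}_{p_2-1}\otimes k\vec{\mathbb{A}}_{p_3-1}$. The simple $\Sigma$-modules are the $k(\vv)$ with $\vv=\sum\ell_i\vx_i$ and $0\leq\ell_i\leq p_i-2$.
\item The indecomposable bundles of rank two are the twists of the indecomposable projective $\Sigma$-modules.
\end{itemize}

\begin{proof}[Proof of Theorem A]
Assertion (1) combines Theorems~\ref{thm:unique} and~\ref{thm:powers}. Since $q(\vom)=-\chi$, the Serre functor rotates $\sigma$ by $1-2\chi$. If $\phi^-(F)>\phi^+(E)+1-2\chi$, then $\Hom(F,\Se E)=0$ in $\svect$, hence $\Hom(E,F)=0$ in $\svect$. The bound is optimal since $\Hom(E,\Se E)\neq0$ for semistable $E$. This proves (2).

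For $\vv=\sum\ell_i\vx_i$ as above, let $M=\bigl(P/(x_1^{\ell_1+1},x_2^{\ell_2+1},x_3^{\ell_3+1})\bigr)(\vv)$. Its eight generators have the classes $\sum e_i\vx_i$ with $e_i\in\{\ell_i,-1\}$. By (F1), the graded space $\Hom^\bullet(M,k(\vu))$ for a simple $\Sigma$-module $k(\vu)$ is $k$ in degree zero if $\vu=\vv$, and vanishes otherwise. So $M$ is the projective cover of the $\Sigma$-module $k(\vv)$. Now (3) follows from Theorem~\ref{thm:powers}(ii) and (iii).
\end{proof}

We record from this proof that the indecomposable bundles of rank two are the twists of the modules in Theorem~\ref{thm:powers}(iii). In particular, they satisfy $N=8$.

\section{Automorphisms and exceptional objects}\label{sect:aut}

We use the theorem of Chen \cite{Ch} that each derived equivalence between triangular algebras is isomorphic to the tensor functor of a two-sided tilting complex.

\subsection{The rigid weight triples}

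\begin{lemma}\label{lem:identity}
An automorphism $\Phi$ of $\svect$ with $\Phi k(\vv)\cong k(\vv)$ for all $\vv$ is isomorphic to the identity.
\end{lemma}
\begin{proof}
The functor $\Phi$ fixes the simple $\Sigma$-modules, so it preserves the module category. By \cite{Ch} it is induced by an automorphism of $\Sigma$, which we may assume to fix the standard primitive idempotents. Now $\Sigma$ is the incidence algebra of a poset, and such an automorphism rescales its standard basis by a multiplicative cocycle. As the poset has a least element, the cocycle is a coboundary, and the automorphism is inner.
\end{proof}

\begin{proposition}\label{prop:standard}
In Theorem C, (iii) implies (i).
\end{proposition}
\begin{proof}
Let $\Phi$ be an automorphism. Put $\LL_0=\ZZ\vom+\ZZ\vc$. If $p_1=2$ we add $\vx_1$ to the generators of $\LL_0$; in this case $(\vx_1)\cong[1]$ by \cite[Proposition~6.8]{KLM}. Since $\Phi$ commutes with $\Se$ and $[1]$, it commutes on objects with all twists from $\LL_0$. These twists therefore rotate $\Phi\sigma$ in the same way as $\sigma$.

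\underline{Step 1: $\Phi\sigma$ is proportional to $\sigma$.} We have $\LL/\ZZ\vc=\prod\ZZ/p_i$, with $\vom$ mapping to $(-1,-1,-1)$. So $\LL_0=\LL$ in the first two cases of (iii), and Theorem~\ref{thm:unique} applies.

For type $(3,3,c)$ the group $\LL_0$ has index three and contains $\vx_3$ and $\vx_1+\vx_2$. We restrict $\sigma$ and $\Phi\sigma$ to $x_3=0$. By Proposition~\ref{prop:rigid} it suffices to show that the restrictions are proportional on the summand $\Dd(3,3)$, since the other summands are its twists by multiples of $\vx_3$. This summand is the derived category of the commutative square, hence of Dynkin type $\mathbb{D}_4$. Its Serre functor $(-\vx_1-\vx_2)[2]$ rotates both restrictions by $2/3$. Their proportionality is now a case of \cite{Qiu}, and we recall the argument.

The Auslander-Reiten translate $\tau$ lowers phases by $1/3$. So by Serre duality all HN-filtrations split, and each indecomposable is semistable. The central charge is an eigenvector of the Coxeter transformation for the simple eigenvalue $e^{-\ii\pi/3}$, hence unique up to a scalar. Along an arrow of the connected Auslander-Reiten quiver the phase grows by an amount in $[0,1/3]$. So the central charge determines all phases up to a common shift.

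\underline{Step 2: $\Phi$ lies in the subgroup described in (i).} By Step 1, $\Phi$ permutes the semistable objects and multiplies $|Z|$ by a constant. So it permutes the objects $k(\vv)[j]$ by Theorem A(3). After composing with a twist and a shift we have $\Phi k\cong k$. Then $\Phi$ preserves phases and fixes all $k(\vv)$ with $\vv\in\LL_0$. If $\LL_0=\LL$, Lemma~\ref{lem:identity} finishes the proof.

For type $(3,3,c)$ we have $c\geq4$. Normalize $\sigma$ such that $k$ has phase zero. By (F1), the objects $Y=k(\vv)[j]$ of phase $1/3$ with $\Hom(k,Y)\neq0$ are $k(-\vx_1)[1]$ and $k(-\vx_2)[1]$. Composing, if necessary, with the automorphism of $\coh$ that exchanges $x_1$ and $x_2$, we may assume that $\Phi$ fixes both. Since $\LL=\LL_0+\{0,-\vx_1,-\vx_2\}$, Lemma~\ref{lem:identity} applies again.
\end{proof}

\subsection{Twists along exceptional cycles}
A family $(E_m)_{m\in\ZZ/l}$, $l\geq2$, of exceptional objects is an \emph{exceptional cycle} if each $\Se E_m$ is a shift of $E_{m+1}$, and $\Hom^\bullet(E_m,E_{m'})=0$ unless $m'\in\{m,m+1\}$. Let such a cycle be given in the derived category of a connected finite dimensional algebra of finite global dimension. By Broomhead, Pauksztello and Ploog \cite[Section~4]{BPP} there is then an automorphism $T$ with triangles
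\begin{equation}\label{eq:twist}
\bigoplus_m\Hom^\bullet(E_m,X)\otimes E_m\to X\to TX\to.
\end{equation}

Let $a,b\geq3$ with $d=\gcd(a,b)\geq2$. The category $\Dd(a,b)$ is equivalent, through $I_0$, to the stable category for the weights $(a,b,2)$. So it is the derived category of $\Lambda=k\vec{\mathbb{A}}_{a-1}\otimes k\vec{\mathbb{A}}_{b-1}$, with Serre functor $\Se=(-\vx_1-\vx_2)[2]$. We write classes as pairs in $\ZZ/a\times\ZZ/b$, and call $(i,j)$ \emph{diagonal} if it is a multiple of $(1,1)$, that is, if $i\equiv j$ modulo $d$.

The generators of $k$ have the classes $(0,0)$, $(-1,0)$, $(0,-1)$ and $(-1,-1)$. Only the first and the last are diagonal. By (F1), the objects
\[
E_m=k(-m(\vx_1+\vx_2)),\qquad0\leq m<l=\lcm(a,b),
\]
form an exceptional cycle. Let $T$ be its twist. Again by (F1), the first term of \eqref{eq:twist} has one summand for each generator of $X$ of diagonal class $\vv$, namely a shift of $k(\vv+\vx_1+\vx_2)$.

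\begin{proposition}\label{prop:exotic}
Assume $p_1=a\geq4$, $p_2=b\geq3$ and $\gcd(a,b)\geq2$. Then some automorphism of $\svect$ does not preserve rank two for indecomposable bundles.
\end{proposition}
\begin{proof}
The module $Y=k[x_1,x_2]/(x_1^2,x_2)$ in $\Dd(a,b)$ has generators of classes $(0,0)$, $(-2,0)$, $(0,-1)$ and $(-2,-1)$. The first class is diagonal, the second one is diagonal only if $d=2$, and the other two are not. So the first term of \eqref{eq:twist} for $Y$ has generators of classes
\[
(1,1),\ (0,1),\ (1,0),\ (0,0),
\]
and for $d=2$ in addition $(-1,1)$, $(-2,1)$, $(-1,0)$, $(-2,0)$. Since $a\geq4$ and $b\geq3$, the five classes $(0,-1)$, $(-2,-1)$, $(1,1)$, $(0,1)$, $(1,0)$ are distinct, and each occurs in exactly one of the first two terms of \eqref{eq:twist}. By (F3) they all occur in $TY$, so $N(TY)\geq5$.

Write $\Sigma=\Lambda\otimes\Gamma$ with $\Gamma=k\vec{\mathbb{A}}_{p_3-1}$. By Lemma~\ref{lem:sod}(c), the subcategory $I_0\Dd(a,b)$ of $\svect$ is generated by the simple $\Sigma$-modules with $\ell_3=0$. So it equals $\Db(\Lambda)\otimes S$ for a simple $\Gamma$-module $S$, and we use this to identify $\Dd(a,b)$ with $\Db(\Lambda)$. Then $T$ is given by a two-sided tilting complex $U$, and $U\otimes\Gamma$ is a two-sided tilting complex for $\Sigma$; see \cite{Ri}. The resulting automorphism of $\svect$ sends $I_0Y$ to $I_0TY$. Now $I_0Y$ is an indecomposable bundle of rank two, whereas $N(I_0TY)\geq10>8$.
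\end{proof}

\begin{proof}[Proof of Theorem C]
The suspension preserves rank two for indecomposables \cite[Corollary~4.8]{KLM}, and automorphisms of $\coh$ preserve the rank. So (i) implies (ii). Assume (ii). By Proposition~\ref{prop:exotic}, two weights with a common factor either include a $2$ or are both equal to $3$. As $\chi<0$, at most one weight is $2$, and the types $(2,3,3)$ and $(3,3,3)$ are excluded. This leaves exactly the cases in (iii). Proposition~\ref{prop:standard} closes the circle.
\end{proof}

\subsection{Exceptional objects and their classes}

\begin{theorem}\label{thm:classes}
Let $p_1\leq p_2\leq p_3$, and assume $p_2\geq a$ and $p_3\geq b$ for one of the pairs $(a,b)=(3,9)$, $(4,6)$, $(5,5)$. Then $\svect$ contains two exceptional objects which have the same class in the Grothendieck group and are not shifts of each other.
\end{theorem}
\begin{proof}
We have $\Lambda\cong e\Sigma e$ for an idempotent $e$, so $\Dd(a,b)$ is a full triangulated subcategory of $\svect$. Hence it suffices to find the two objects in $\Dd(a,b)$.

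By Lemma~\ref{lem:sod}(d), the twists $(\vx_1)$ and $(\vx_2)$ act on $K=\mathrm{K}_0(\Dd(a,b))\otimes\CC$ with eigenvalues that are non-trivial $a$-th, respectively $b$-th, roots of unity. For our three pairs, no product of two such roots equals $-1$. So $-1$ is not an eigenvalue of $\Se$. Let $V\subset K$ be spanned by the classes of the $E_m$. By \eqref{eq:twist} we have $(T-1)K\subset V$ and $TE_m\cong\Se^{-1}E_m[1]$. Thus $T-1$ is invertible on $V$, and $K=V\oplus\ker(T-1)$. It follows that $F=T^{2l}$ acts trivially on the Grothendieck group. Moreover $Fk\cong k[\nu]$ with $\nu=2l(2/a+2/b-1)\neq0$.

Assume that $Fk(\vv)\cong k(\vv)[\nu_{\vv}]$ for all $\vv$. If $F$ shifts two objects $X,X'$ with $\Hom^\bullet(X,X')\neq0$, then it shifts them by the same amount, since this graded space is finite dimensional. Applied to the pairs $k(\vv),k(\vv-\vx_i)$, this gives $\nu_{\vv}=\nu$ for all $\vv$.

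On the other hand, let $Y=\bigl(k[x_1,x_2]/(x_1^r,x_2^s)\bigr)(w\vx_1)$, where $(r,s,w)$ is $(1,3,2)$, $(2,2,1)$ or $(1,1,2)$ for our three pairs, respectively. Its generators have the classes $(w,0)$, $(w-r,0)$, $(w,-s)$, $(w-r,-s)$, none of which is diagonal. So $FY\cong Y$. Since $\Hom^\bullet(Y,k(w\vx_1))\neq0$, we obtain $\nu=0$, a contradiction. Hence for some $\vv$ the exceptional objects $k(\vv)$ and $Fk(\vv)$ have the required properties.
\end{proof}

\section{Comments and problems}\label{sect:comments}

\subsection{More than three weights}
With four or more weights, $\svect$ is fractional Calabi-Yau only for type $(2,2,2,2)$; see \cite{HIMO}. This is the reason for stating Theorem A for weight triples.

\subsection{Open problems}
Theorem C decides when the automorphism group has the expected generators. We do not determine the group when (iii) fails.

Theorem~\ref{thm:classes} covers all triples with $\chi<0$ except $(2,3,7)$, $(2,3,8)$, $(2,4,5)$, $(3,4,4)$, $(3,4,5)$, $(4,4,4)$, $(4,4,5)$ and $(3,3,c)$ with $4\leq c\leq8$. For these twelve we leave open whether an exceptional object is determined, up to shift, by its class.

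\end{document}
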